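\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide,mathtools,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\renewcommand{\d}{{\mathrm{\,d}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cd}{\mathrm{CD}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\optgeo}{\mathrm{OptGeo}}
\newcommand{\Flow}{\mathrm{Flow}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\begin{abstract}
We prove, with no assumption on branching, that a length space verifying $\cd(K,N)$ on all balls of a fixed radius verifies $\cd(K',N)$ globally, with a loss of optimal order in the radius. For $N>4$ we also show that no nontrivial curvature condition can contain the Finsler manifolds with $\Ric_N\geq K$, be stable under measured Gromov--Hausdorff convergence, and globalize without loss.
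\end{abstract}
\title{Globalization of $\cd(K,N)$ on Branching Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The \textit{curvature-dimension condition} $\cd(K,N)$ of Lott--Villani and Sturm \cite{LV,St} expresses a lower Ricci bound through the behavior of entropy along optimal transports.

A classical Ricci bound is local, and a basic question is whether the same is true of $\cd(K,N)$. For essentially non-branching length spaces, Cavalletti--Milman \cite{CM} proved that $\cd_{\loc}(K,N)$ implies $\cd(K,N)$ when the measure is finite, and Li \cite{Li} extended this to locally finite measures. The non-branching hypothesis is lost in limits, already for normed spaces, and it cannot simply be omitted. Rajala \cite{Ra16} constructed, for each $K'$, a compact $\cd_{\loc}(0,4)$ geodesic space failing $\cd(K',\infty)$. By joining these he obtained a noncompact one with no global bound at all.

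Two questions remain. Does some global bound survive on branching spaces, for instance on every compact one? And can the non-branching hypothesis be replaced by a stable condition without giving up Finsler geometry? We answer the first positively and, for $N>4$, the second negatively.

We say that $\cd(K,N)$ holds \emph{at scale $r$} if its defining inequality holds for all pairs of measures supported in a common ball of radius $r$.

\begin{theorem}[Globalization]\label{thm:main}
For every $N\in(1,\infty)$ there is a constant $C(N)$ with the following property. Let $(X,d,\m)$ be a complete separable length space with a locally finite Borel measure of full support. If $(X,d,\m)$ verifies $\cd(K,N)$ at scale $r$, then it verifies $\cd(K',N)$ with
\[
K'=-C(N)\max\{-K,r^{-2}\}.
\]
\end{theorem}

The dimension parameter is unchanged. For $N\geq4$, rescaling one of Rajala's compact examples shows that the order $r^{-2}$ is optimal, and his noncompact example shows that a uniform scale is needed. On compact spaces such a scale always exists.

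\begin{corollary}\label{cor:compact}
Let $X$ be a compact length space verifying $\cd_{\loc}(K,N)$, $N\in(1,\infty)$. Then $X$ verifies $\cd(K',N)$ for some $K'\in\R$. The same is true of each connected covering space of $X$, with the lifted length metric and measure.
\end{corollary}

For the second question, let $\mathfrak F(K,N)$ denote the class of closed connected smooth reversible Finsler manifolds, equipped with smooth positive measures, that satisfy $\Ric_N\geq K$ in the sense of Ohta \cite{Oh}. A space is \emph{locally modeled} on a class if every point has an open neighborhood admitting a measure-preserving isometry onto an open subset of a member of the class.

\begin{theorem}\label{thm:nogo}
Let $K\in\R$ and $N\in(4,\infty)$. Suppose that a class $\mathcal C$ of compact length metric-measure spaces
\begin{enumerate}
\item[(F)] contains $\mathfrak F(K,N)$;
\item[(S)] is closed under measured Gromov--Hausdorff convergence;
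\item[(L)] contains every compact length space locally modeled on $\mathcal C$.
\end{enumerate}
Then $\mathcal C$ contains every compact length metric-measure space.
\end{theorem}

Any two of the three requirements can be met. The class $\cd(K,N)$ satisfies (F) and (S), the class $\mathrm{RCD}(K,N)$ satisfies (S) and (L), and the non-branching $\cd(K,N)$ spaces satisfy (F) and (L). We do not claim that the threshold $N>4$ is optimal.

The needle decomposition behind \cite{CM,Li} is not used here. The main difficulty in Theorem \ref{thm:main} lies in transports that move each point by a tiny distance $\delta$ but are spread over a large region. Suppose such a transport is divided into local pieces and each piece is interpolated separately. The interpolants may then overlap, which produces an error of order $\delta$, whereas a Ricci bound tolerates only $\delta^2$. We instead cut the transport along walls that no optimal geodesic can cross in one of the two directions, so that the two sides have disjoint midpoints. The wall is chosen by a minimum-cut problem with a barrier, and the mass it intercepts can be redistributed at cost $O(\delta^2)$. A number of cuts depending only on $N$ makes every piece local.

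Several ideas are borrowed. The choice of the wall imitates Gromov's $\mu$-bubbles \cite{Gr}. The nested cuts of Lemma \ref{lem:improve} are a form of the principal partition from submodular optimization \cite{Fu}. A strong Brunn--Minkowski inequality was shown to characterize $\cd(K,N)$ on essentially non-branching spaces by Magnabosco--Portinale--Rossi \cite{MPR}. Entropy-optimal intermediate measures and repeated bisection appear in \cite{Ra12,BS}. The examples for Theorem \ref{thm:nogo} exploit the flat faces of the $\ell^\infty$ ball, as Rajala's do. The new point there is that any closed manifold of dimension at least two can serve as a factor, with local models that are limits of closed Finsler manifolds of positive weighted Ricci curvature.

Section \ref{sec:prelim} collects definitions and preliminary facts.

Section \ref{sec:cuts} develops the cut decomposition.

Section \ref{sec:global} proves Theorem \ref{thm:main} and Corollary \ref{cor:compact}.

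Section \ref{sec:finsler}, which is independent of the previous two, proves Theorem \ref{thm:nogo}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Curvature-Dimension Condition}
A metric-measure space $(X,d,\m)$ is complete and separable, and $\m$ is a locally finite Borel measure of full support. We fix $N\in(1,\infty)$. Optimality always refers to the cost $d^2/2$, and we use the standard facts of \cite[Chapters 5 and 7]{Vi09}. A \emph{plan} is a finite Borel measure on $X\times X$.

We write $\mathcal P_2(X,\m)$ for the absolutely continuous probabilities with finite second moment, and $\optgeo(\mu_0,\mu_1)$ for the set of optimal dynamical plans. Given such a plan $\nu$, its marginal at time $t$ is $\mu_t$, with density $\rho_t$ when it has one. The length of a geodesic $\gamma\colon[0,1]\to X$ is $\ell(\gamma)$.

For $\mu=\rho\m+\mu^s$ with $\mu^s\perp\m$, put $\E_N(\mu)\coloneqq\int\rho^{1-1/N}\d\m$. By H\"older's inequality, a probability concentrated on a set $Z$ satisfies
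\begin{equation}\label{eq:holder}
\E_N(\mu)\leq\m(Z)^{1/N}.
\end{equation}
For $K<0$ the distortion coefficients are
\[
\sigma^{(t)}_{K,N}(\ell)\coloneqq\frac{\sinh(t\ell\sqrt{-K/N})}{\sinh(\ell\sqrt{-K/N})},\qquad
\tau^{(t)}_{K,N}(\ell)\coloneqq t^{1/N}\sigma^{(t)}_{K,N-1}(\ell)^{1-1/N},
\]
with value $t$ at $\ell=0$. They are non-increasing in $\ell$. For $K\geq0$ see \cite{St}; we only use that the coefficients are non-decreasing in $K$.

\begin{definition}
The space verifies $\cd(K,N)$ if for all $\mu_0,\mu_1\in\mathcal P_2(X,\m)$ there is $\nu\in\optgeo(\mu_0,\mu_1)$ such that, for all $t\in[0,1]$ and $N'\geq N$, we have $\mu_t\ll\m$ and
\begin{equation}\label{eq:cd}
\E_{N'}(\mu_t)\geq\int\Big[\tau^{(1-t)}_{K,N'}(\ell(\gamma))\rho_0(\gamma_0)^{-1/N'}+\tau^{(t)}_{K,N'}(\ell(\gamma))\rho_1(\gamma_1)^{-1/N'}\Big]\d\nu.
\end{equation}
It verifies $\cd(K,N)$ \emph{at scale $r$} if this holds whenever $\mu_0,\mu_1$ are supported in one ball $B_r(x)$. It verifies $\cd_{\loc}(K,N)$ if every point has a neighborhood such that this holds for $\mu_0,\mu_1$ supported there.
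\end{definition}

In Theorem \ref{thm:main} we may replace $r$ by $\max\{-K,r^{-2}\}^{-1/2}$ and then rescale the distance. It therefore suffices to prove $\cd(-C(N),N)$ under the following normalization.

\begin{convention}\label{conv}
Until the end of the proof of Theorem \ref{thm:main}, $X$ is a length space verifying $\cd(-1,N)$ at scale $30$.
\end{convention}

Let $\epsilon<s\leq30$. Apply \eqref{eq:cd} to a measure $\mu_0$ supported in $B_\epsilon(x)$ and to the uniform measure $\mu_1$ on a compact subset of $B_s(x)$. By \eqref{eq:holder} and inner regularity,
\[
\m(B_{ts+2\epsilon}(x))\geq\tau^{(t)}_{-1,N}(60)^N\,\m(B_s(x)).
\]
Small $t,\epsilon$ show that $\m(B_s(x))<\infty$. The choice $t=1/120$, $\epsilon=s/240$ gives an integer $D=D(N)$ with
\begin{equation}\label{eq:doubling}
\m(B_s(x))\leq D\,\m(B_{s/60}(x)),\qquad s\leq30.
\end{equation}
Thus the Lebesgue density theorem holds and $X$ is locally compact. By the Hopf--Rinow theorem $X$ is proper and geodesic.

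\subsection{Truncated Entropies}
Let $\mathcal F$ be the set of bounded continuous concave functions $\Phi\colon[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. For $\Phi\in\mathcal F$ the function $U(\rho)=\rho\Phi(1/\rho)$ is concave and non-decreasing. Set
\[
S_\Phi(\rho\m+\mu^s)\coloneqq\int U(\rho)\d\m,\qquad \Phi^*(u)\coloneqq\sup_{\rho\geq0}\,(U(\rho)-u\rho).
\]
On $(0,\infty)$ the function $\Phi^*$ is finite, convex and non-increasing, and it vanishes for $u\geq\sup\Phi$. The usual Legendre representation reads
\begin{equation}\label{eq:legendre}
S_\Phi(\mu)=\inf_u\Big\{\int u\d\mu+\int\Phi^*(u)\d\m\Big\}.
\end{equation}
Here $u$ ranges over the \emph{admissible} functions: those that are bounded and continuous, with $\inf u>0$ and $u\geq\sup\Phi$ outside a compact set. To approach the infimum, take $u=\max\{\epsilon,U'(\rho)\}$ on a large ball, reset $u=\epsilon$ there on an $\m$-null set carrying $\mu^s$, and use Lusin's theorem. In particular, $S_\Phi$ is weakly upper semicontinuous.

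For $\Phi(v)=\min\{v^{1/N'},a\}$ we write $\E_{N',a}\coloneqq S_\Phi$. This functional is continuous in total variation and increases to $\E_{N'}$ as $a\to\infty$. For measures on a fixed compact set $Y$ we have $0\leq\E_N-\E_{N,a}\leq a^{1-N}\m(Y)$, so $\E_N$ is upper semicontinuous on them.

\subsection{Lengths of Optimal Geodesics}
Part (2) below is a version of the metric Brenier theorem of \cite{AGS}.

\begin{lemma}\label{lem:length}
\begin{enumerate}
\item Let $\gamma,\gamma'$ be geodesics whose pairs of endpoints lie in one cyclically monotone set. If $\gamma_t=\gamma'_t$ for some $t\in(0,1)$, then
\[
\ell(\gamma)=\ell(\gamma')=d(\gamma_0,\gamma'_1)=d(\gamma'_0,\gamma_1).
\]
\item If $\mu_0,\mu_1\in\mathcal P_2(X,\m)$, then the law of $d(x,y)$ is the same under all optimal plans between them.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ell,\ell'$ for the two lengths. Assertion (1) follows from
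\begin{align*}
\ell^2+\ell'^2\leq d^2(\gamma_0,\gamma'_1)+d^2(\gamma'_0,\gamma_1)&\leq(t\ell+(1-t)\ell')^2+(t\ell'+(1-t)\ell)^2\\
&=\ell^2+\ell'^2-2t(1-t)(\ell-\ell')^2.
\end{align*}

For (2), let $\pi,\pi'$ be optimal. The support $G$ of $\pi+\pi'$ is cyclically monotone. Given rationals $0<a<b$, let $E$ be the $\sigma$-compact set of points $x$ admitting $(x,y),(x,y')\in G$ with $d(x,y)\leq a$ and $d(x,y')\geq b$. Fix such $x,y'$, and let $x_s$ be the point at distance $s$ from $x$ on a geodesic to $y'$. For $z\in B_{\epsilon s}(x_s)$ and $(z,w)\in G$, monotonicity gives
\[
d^2(x,y')+d^2(z,w)\leq(d(x,z)+d(z,w))^2+d^2(z,y').
\]
Since $d(x,z)\leq(1+\epsilon)s$ and $d(z,y')\leq d(x,y')-(1-\epsilon)s$, we obtain $d(z,w)\geq\frac{1-\epsilon}{1+\epsilon}b-s$. This exceeds $a$ for a fixed small $\epsilon$ and all small $s$, so $B_{\epsilon s}(x_s)$ misses $E$. By \eqref{eq:doubling} no point of $E$ is a density point, and $\m(E)=0$. Hence $d(x,y)$ coincides $(\pi+\pi')$-a.e. with a function of $x$ alone.
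\end{proof}

\section{Cut Decomposition}\label{sec:cuts}

\subsection{Contact Sets and Cuts}
\begin{definition}
Let $P,Q\subset X$ be bounded Borel sets, and let $\varphi,\psi$ be continuous on $\overline P,\overline Q$ with $\varphi(x)+\psi(y)\leq d^2(x,y)/2$. For $L>0$ we call
\[
\Gamma=\{(x,y)\in P\times Q:\varphi(x)+\psi(y)=d^2(x,y)/2,\ d(x,y)\leq L\}
\]
a \emph{contact set of range $L$}, with source $P$ and target $Q$. Its \emph{restrictions} are the contact sets $\Gamma[A,B]\coloneqq\Gamma\cap(A\times B)$, with Borel source $A\subset P$ and target $B\subset Q$. The bounded analytic set of all midpoints of pairs in $\Gamma$ is denoted by $Z(\Gamma)$.
\end{definition}

Kantorovich duality and Lemma \ref{lem:length} give three properties.
\begin{enumerate}
\item[(C1)] A compactly supported optimal plan with $d\leq L$ a.e. is concentrated on a contact set of range $L$ with compact source and target.
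\item[(C2)] Every plan on $\Gamma$ is optimal. If its marginals are absolutely continuous, then every optimal plan with these marginals is concentrated on $\Gamma$.
\item[(C3)] If $z$ is a midpoint of both $(x,y)\in\Gamma$ and $(x',y')\in\Gamma$, then $(x,y')\in\Gamma$, and $z$ is a midpoint of this pair.
\end{enumerate}

A \emph{cut} of $\Gamma$ is a pair $T=(A,B)$ of Borel sets $A\subset P$, $B\subset Q$ such that $(x,y)\in\Gamma$ and $x\in A$ imply $y\in B$. Cuts are closed under countable unions and intersections, taken componentwise. By (C3),
\begin{equation}\label{eq:disjoint}
Z(\Gamma[A,B])\cap Z(\Gamma[P\setminus A,Q\setminus B])=\emptyset.
\end{equation}

A functional of the form $\mathcal J(A,B)=\mathrm{const}+\omega_0(A)+\omega_1(B)$, with finite signed measures $\omega_i$, attains its infimum over all cuts. Indeed, $\mathcal J(T\cup T')+\mathcal J(T\cap T')=\mathcal J(T)+\mathcal J(T')$, so $\mathcal J-\inf\mathcal J$ is subadditive under unions. If $\mathcal J(T_i)\leq\inf\mathcal J+2^{-i}$, then $\bigcap_k\bigcup_{i\geq k}T_i$ is a minimizer.

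For measures $\alpha,\beta$ that are finite on $P,Q$, let $\Flow(\Gamma;\alpha,\beta)$ be the largest mass of a plan on $\Gamma$ whose marginals are at most $\alpha$ and $\beta$. Strassen's theorem gives the max-flow min-cut formula
\begin{equation}\label{eq:maxflow}
\Flow(\Gamma;\alpha,\beta)=\min_{(A,B)\text{ cut}}\{\alpha(P\setminus A)+\beta(B)\}.
\end{equation}
This is \cite[Theorem 1.27]{Vi03} for the compact relation $\overline\Gamma$ and the measures $\alpha|_P,\beta|_Q$, after adding an isolated unrelated point on each side to equalize the masses. Note that $\overline\Gamma\cap(P\times Q)=\Gamma$. We abbreviate $M_\lambda(\Gamma)\coloneqq\Flow(\Gamma;\lambda\m,\m)$.

\subsection{Brunn--Minkowski and Entropy Inequalities}
Put
\[
\M(p,q)\coloneqq\Big(\frac{p^{1/N}+q^{1/N}}2\Big)^N,\qquad g(\lambda)\coloneqq\M(1,\lambda).
\]
Differentiation gives $0\leq\lambda g'\leq g$ and $0\leq-\lambda^2g''\leq g$. For $I=[a,b]\subset(0,\infty)$, let $g_I$ be the continuous function that equals $g$ on $I$, is proportional to $\lambda$ on $[0,a]$, and is constant on $[b,\infty)$. It is concave and $g_I\leq g$. Hence $\theta_I\coloneqq-g_I''$ is a finite positive measure on $I$, and
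\begin{equation}\label{eq:theta}
\int\min\{\lambda p,q\}\d\theta_I(\lambda)=p\,g_I(q/p)\leq\M(p,q),\quad\text{with equality if }q/p\in I.
\end{equation}

\begin{definition}
A contact set \emph{carries} $(p,q)\in(0,\infty)^2$ if some probability on it has marginals at most $\m/p$ and $\m/q$. For $c\in(0,1]$, it verifies $\BM(c)$ if
\[
\m(Z(\Gamma'))\geq c\,\M(p,q)
\]
whenever a restriction $\Gamma'$ of it carries $(p,q)$.
\end{definition}

\begin{lemma}\label{lem:improve}
If $\Gamma$ verifies $\BM(c)$, then for every $I$
\begin{equation}\label{eq:improve}
\m(Z(\Gamma))\geq c\int M_\lambda(\Gamma)\d\theta_I(\lambda).
\end{equation}
Moreover, if $\rho_0,\rho_1\in L^1(\m)$, every plan $\pi$ on $\Gamma$ with marginals at most $\rho_0\m$ and $\rho_1\m$ satisfies
\begin{equation}\label{eq:sbm}
\m(Z(\Gamma))\geq c\int\M\big(\rho_0(x)^{-1},\rho_1(y)^{-1}\big)\d\pi.
\end{equation}
\end{lemma}

\begin{proof}
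Subdivide $I=[\lambda_1,\lambda_n]$ by points $\lambda_1<\dots<\lambda_n$ with $\lambda_{i+1}\leq(1+\eta)\lambda_i$. Let $T_i=(A_i,B_i)$ be a cut minimizing $\mathcal J_i(A,B)=\lambda_i\m(P\setminus A)+\m(B)$. Since
\[
\mathcal J_{i+1}(T_i\cup T_{i+1})-\mathcal J_{i+1}(T_{i+1})\leq\mathcal J_i(T_i)-\mathcal J_i(T_i\cap T_{i+1})\leq0,
\]
we may take the $T_i$ increasing. Add $T_0=(\emptyset,\emptyset)$ and $T_{n+1}=(P,Q)$. For $0\leq i\leq n$ put
\[
P_i=A_{i+1}\setminus A_i,\qquad Q_i=B_{i+1}\setminus B_i,\qquad\Gamma_i=\Gamma[P_i,Q_i].
\]
The sets $Z(\Gamma_i)$ are disjoint by \eqref{eq:disjoint}.

If $(A',B')$ is a cut of $\Gamma_i$, then $T_i\cup(A',B')$ is a cut of $\Gamma$. For $i\geq1$, minimality of $T_i$ gives $\m(B')\geq\lambda_i\m(A')$, so $M_{\lambda_i}(\Gamma_i)=\lambda_i\m(P_i)$ by \eqref{eq:maxflow}. For $i=0$, minimality of $T_1$ gives $M_{\lambda_1}(\Gamma_0)=\m(Q_0)$. Thus $\Gamma_i$ carries $(p_i,q_i)$ unless this pair vanishes, where
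\[
(p_0,q_0)=(\m(Q_0)/\lambda_1,\m(Q_0)),\qquad(p_i,q_i)=(\m(P_i),\lambda_i\m(P_i))\quad(i\geq1).
\]
For $1\leq i<n$, the inequality $\mathcal J_{i+1}(T_{i+1})\leq\mathcal J_{i+1}(T_i)$ yields $\m(Q_i)\leq(1+\eta)q_i$. Therefore
\[
M_{\lambda_j}(\Gamma)=\sum_{i<j}\m(Q_i)+\lambda_j\sum_{i\geq j}\m(P_i)\leq(1+\eta)\sum_i\min\{\lambda_jp_i,q_i\}.
\]
Also $M_\lambda\leq(1+\eta)M_{\lambda_j}$ for $\lambda\in[\lambda_j,\lambda_{j+1}]$. Integrating and using \eqref{eq:theta},
\[
c\int M_\lambda(\Gamma)\d\theta_I\leq(1+\eta)^2\sum_ic\,\M(p_i,q_i)\leq(1+\eta)^2\m(Z(\Gamma)).
\]
Letting $\eta\to0$ proves \eqref{eq:improve}. Finally, the plan $\min\{\lambda/\rho_0(x),1/\rho_1(y)\}\,\pi$ is a competitor for $M_\lambda(\Gamma)$. Hence \eqref{eq:sbm} follows from \eqref{eq:improve} and \eqref{eq:theta} as $I$ exhausts $(0,\infty)$.
\end{proof}

\begin{lemma}\label{lem:entropy}
Let $\Gamma$ have compact source and target and verify $\BM(c)$. Let $\pi$ be a probability on $\Gamma$ with marginals $\mu_i=\rho_i\m$. Then there is $\nu\in\optgeo(\mu_0,\mu_1)$ such that, for all $N'\geq N$ and $a>0$,
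\begin{equation}\label{eq:midpoint}
\E_{N',a}(\mu_{1/2})\geq\frac{c^{1/N'}}2\big(\E_{N',a}(\mu_0)+\E_{N',a}(\mu_1)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $w(x,y)=c\,\M(\rho_0(x)^{-1},\rho_1(y)^{-1})$. Then $w^{1/N'}\geq\frac12c^{1/N'}(\rho_0^{-1/N'}+\rho_1^{-1/N'})$. So it suffices to find $\nu$ with $S_\Phi(\mu_{1/2})\geq\int\Phi(w)\d\pi$ for all $\Phi\in\mathcal F$.

\textbf{Reduction by duality.} By \eqref{eq:legendre}, we need one $\nu$ at which all the functions
\[
H_{\Phi,u}(\nu)=\int u(\gamma_{1/2})\d\nu+\int\Phi^*(u)\d\m-\int\Phi(w)\d\pi,
\]
with $u$ admissible for $\Phi$, are non-negative. They are continuous and affine on the compact convex set $\optgeo(\mu_0,\mu_1)$. As $\Phi^*(u)$ is jointly convex in $(\Phi,u)$, any convex combination of them dominates another one. By the minimax theorem and compactness, it is enough to show $\max H_{\Phi,u}\geq0$ for each fixed $(\Phi,u)$.

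For $(x,y)\in\Gamma$, let $\bar u(x,y)$ be the maximum of $u$ over the midpoints of $(x,y)$. Set $\bar u=-\infty$ off $\Gamma$. This function is upper semicontinuous and bounded above. Kantorovich duality \cite[Theorem 5.10]{Vi09}, (C2) and measurable selection give
\[
\max_\nu\int u(\gamma_{1/2})\d\nu\geq\inf\Big\{\int\xi\d\mu_0+\int\zeta\d\mu_1\Big\},
\]
where $\xi,\zeta$ range over continuous functions on $P,Q$ with $\xi(x)+\zeta(y)\geq\bar u(x,y)$. It remains to prove, for such $\xi,\zeta$, that
\begin{equation}\label{eq:dualgoal}
\int\Phi^*(u)\d\m\geq\int\big[\Phi(w)-\xi(x)-\zeta(y)\big]\d\pi.
\end{equation}

\textbf{Integration over level sets.} Fix $b>0$ and put $Z_s=Z(\Gamma[\{\xi\leq s\},\{\zeta\leq b-s\}])$. If $z\in Z_s\cap Z_{s'}$ with $s<s'$, then (C3) gives $u(z)\leq s+b-s'$. So $\{s:z\in Z_s\}$ has diameter at most $(b-u(z))^+$. Applying \eqref{eq:sbm} to the corresponding restrictions of $\pi$, we get
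\[
\int(b-u)^+\d\m\geq\int_\R\m(Z_s)\d s\geq\int\big(b-\xi(x)-\zeta(y)\big)^+w\d\pi.
\]
On $(0,\infty)$, the function $\Phi^*$ is the mixture of the functions $(b-\cdot)^+$ with respect to the positive measure $(\Phi^*)''$. Since $\xi+\zeta>0$ on $\Gamma$, it follows that
\[
\int\Phi^*(u)\d\m\geq\int\Phi^*(\xi+\zeta)\,w\d\pi.
\]
Taking $\rho=1/w$ in the definition of $\Phi^*$ gives \eqref{eq:dualgoal}.
\end{proof}

\subsection{Cutting along a Lipschitz Function}
The following estimate is the core of the proof.

\begin{proposition}[Cutting at quadratic cost]\label{prop:wall}
There is an absolute constant $C_0$ with the following property. Let $\Gamma$ be a contact set of range $\delta\leq1/8$ carrying $(p,q)$, and let $f\colon X\to\R$ be $1$-Lipschitz. Then $\Gamma$ has restrictions $\Gamma^-$ and $\Gamma^+$, with sources in $\{f\leq2\}$ and $\{f\geq-2\}$ respectively, such that $Z(\Gamma^-)\cap Z(\Gamma^+)=\emptyset$ and
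\[
\int\big(M_\lambda(\Gamma^-)+M_\lambda(\Gamma^+)\big)\d\theta_I(\lambda)\geq(1-C_0\delta^2)\,\M(p,q),\qquad I=\Big[\frac q{2p},\frac{2q}p\Big].
\]
\end{proposition}

\begin{proof}
Let $\pi$ be a probability on $\Gamma$ with marginals $\mu_0\leq\m/p$ and $\mu_1\leq\m/q$. For a cut $T=(A,B)$ write
\[
\hat A=\Gamma\cap(A\times Q),\qquad\hat B=\Gamma\cap(P\times B),\qquad\partial T=\hat B\setminus\hat A.
\]
Then $\hat A\subset\hat B$ and $\pi(\partial T)=\mu_1(B)-\mu_0(A)$. On $\Gamma$ put $F(x,y)=(f(x)+f(y))/2$ and $\Lambda_s=\{|F-s|\leq\delta\}$. For every $s\in\R$,
\[
T_s=(A_s,B_s)=\big(P\cap\{f\leq s-\delta/2\},\ Q\cap\{f\leq s+\delta/2\}\big)
\]
is a cut, and $\{F\leq s-\delta\}\subset\hat A_s\subset\hat B_s\subset\{F\leq s+\delta\}$.

Set $s_k=1-2^{-k}$ and $\epsilon_k=2^{k+3}\delta$, and let $n\geq0$ be the largest index with $\epsilon_n\leq1$. For $0\leq k\leq n$ the interval $I_k=(s_k+\delta,s_{k+1}-\delta)$ has length at least $2^{-k-2}$. Averaging over it shows that every Borel set $E\subset\Gamma$ admits $s\in I_k$ with
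\begin{equation}\label{eq:layer}
\pi(E\cap\Lambda_s)\leq\epsilon_k\,\pi(E\cap\{F\geq s_k\}).
\end{equation}
The same holds with $-F$ in place of $F$.

\textbf{Choice of the cut.} Define a non-decreasing barrier $h$ by
\[
h=0\text{ on }(-\infty,s_1),\quad h=4\epsilon_k\text{ on }[s_k,s_{k+1})\ \ (1\leq k\leq n),\quad h=4\epsilon_{n+1}\text{ on }[s_{n+1},\infty).
\]
Let $T=(A,B)$ be a cut minimizing
\[
\mathcal J(T)=\pi(\partial T)+\int_{\hat B}h(F)\d\pi+\int_{\Gamma\setminus\hat A}h(-F)\d\pi.
\]
This problem has a symmetry: exchange $x$ and $y$, replace $f$ by $-f$, and replace $(A,B)$ by $(Q\setminus B,P\setminus A)$.

For $s\in I_0$ both integrals in $\mathcal J(T_s)$ vanish, and $\partial T_s\subset\Lambda_s$. Thus \eqref{eq:layer} gives
\begin{equation}\label{eq:flux}
\pi(\partial T)\leq8\delta.
\end{equation}

\textbf{Decay along the barrier.} Put $y_k=\pi(\hat B\cap\{F\geq s_k\})$ and $b_k=\pi(\partial T\cap\{F\geq s_k\})$. For $k\leq n$, choose $s\in I_k$ with $\pi(\hat B\cap\Lambda_s)\leq\epsilon_ky_k$, and compare $T$ with $T\cap T_s$.

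Nothing changes on $\{F<s-\delta\}$. The last integral in $\mathcal J$ is unchanged, because $h(-F)=0$ elsewhere. Within $\Lambda_s$ the new boundary lies in $\hat B$. On $\{F>s+\delta\}$ both sets associated with the new cut are empty. Since $h(s_{k+1})=8\epsilon_k$, minimality gives
\[
b_{k+1}+8\epsilon_ky_{k+1}\leq\epsilon_ky_k.
\]
Hence $y_k\leq8^{-k}$ and $b_{k+1}\leq8\delta\,4^{-k}$. Together with \eqref{eq:flux} and the symmetry, this yields for $0\leq k\leq n$
\begin{gather}
\pi(\hat B\cap\{F\geq s_k\})\leq8^{-k},\qquad\pi(\{F\leq-s_k\}\setminus\hat A)\leq8^{-k},\label{eq:decay1}\\
\pi(\partial T\cap\{\pm F\geq s_k\})\leq32\delta\,4^{-k}.\label{eq:decay2}
\end{gather}

\textbf{Almost minimality.} Let $T'=(A',B')\subset T$ be any cut, and put $v=\mu_0(A\setminus A')=\pi(\hat A\setminus\hat A')$. For $k\leq n$, choose $s\in I_k$ with $\pi((\hat A\setminus\hat A')\cap\Lambda_{-s})\leq\epsilon_kv$. Consider the cut
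\[
T''=T'\cup(T\cap T_{-s}).
\]
Its associated subsets of $\Gamma$ agree with those of $T$ on $\{F<-s-\delta\}$, and with those of $T'$ on $\{F>-s+\delta\}$. Within $\Lambda_{-s}$ we use $\partial T''\subset\partial T\cup(\hat A\setminus\hat A')$. By \eqref{eq:decay2},
\[
\pi(\partial T'')\leq\pi(\partial T')+32\delta\,4^{-k}+\epsilon_kv.
\]
In passing from $T$ to $T''$, the first integral in $\mathcal J$ does not increase. The second increases by at most $4\epsilon_kv$, because $\hat A\setminus\hat A''\subset(\hat A\setminus\hat A')\cap\{-F<s_{k+1}\}$. Minimality now gives
\[
\mu_1(B\setminus B')-v=\pi(\partial T)-\pi(\partial T')\leq5\epsilon_kv+32\delta\,4^{-k}.
\]
Let $t\in(0,1]$. If $t\geq40\delta$, use this with the index $k\leq n$ for which $5\epsilon_k\leq t<10\epsilon_k$. Otherwise use \eqref{eq:flux}. In both cases
\begin{equation}\label{eq:hall}
\mu_1(B\setminus B')\leq(1+t)\mu_0(A\setminus A')+R(t),\qquad R(t)\coloneqq32\delta\min\{1,(80\delta/t)^2\}.
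\end{equation}

\textbf{Redistribution of the mass.} The cuts of $\Gamma[A,B]$ are exactly the cuts $T'\subset T$. By \eqref{eq:maxflow} and \eqref{eq:hall},
\[
\Flow(\Gamma[A,B];(1+t)\mu_0,\mu_1)\geq\mu_1(B)-R(t).
\]
The restriction of $\pi$ to $\Gamma[P\setminus A,Q\setminus B]$ has mass $1-\mu_1(B)$. So with capacities $((1+t)\mu_0,\mu_1)$, the flows on the two sides of $T$ add up to at least $1-R(t)$. By symmetry, the same holds with capacities $(\mu_0,(1+t)\mu_1)$.

Define
\[
\Gamma^-=\Gamma[A\cap\{f\leq2\},B],\qquad\Gamma^+=\Gamma[(P\setminus A)\cap\{f\geq-2\},Q\setminus B].
\]
Their midpoint sets are disjoint by \eqref{eq:disjoint}. By \eqref{eq:decay1}, each of the two discarded parts of $P$ has $\mu_0$-measure at most $8^{-n}\leq(16\delta)^3$. The flow bounds therefore hold for $\Gamma^\pm$ with $R$ replaced by $\tilde R\coloneqq R+4(16\delta)^3$.

Put $u=q/p$. For $\lambda=u(1+t)$, multiply the first pair of flows by $q$. For $\lambda=u/(1+t)$, multiply the second pair by $q/(1+t)$. In either case the marginals become at most $\lambda\m$ and $\m$, so
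\[
M_\lambda(\Gamma^-)+M_\lambda(\Gamma^+)\geq(1-\tilde R(t))\min\{\lambda p,q\}.
\]
By \eqref{eq:theta}, $\min\{\lambda p,q\}\,\theta_I/\M(p,q)$ is a probability on $I$. In the interior of $I$ its density is at most $ug(\lambda)/(\lambda^2g(u))\leq8/u$, and both endpoints correspond to $t=1$. Since $|\mathrm d\lambda/\mathrm dt|\leq u$ on both branches, the relative loss after integration is at most
\[
16\int_0^1\tilde R(t)\d t+\tilde R(1)\leq C_0\delta^2.\qedhere
\]
\end{proof}

\section{From $\cd(K,N)$ at a Fixed Scale to $\cd(K',N)$}\label{sec:global}

\subsection{Short transports}
Fix $\delta_0\in(0,1/8]$ with $C_0\delta_0^2\leq1/2$.

\begin{proposition}\label{prop:short}
There is $C_1=C_1(N)>0$ such that every contact set of range $\delta\leq\delta_0$ verifies $\BM(e^{-C_1\delta^2})$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be a maximal $1$-separated subset of $X$. If $o,o'\in\mathcal N$ and $d(o,o')\leq13$, then $B_{1/2}(o')\subset B_{14}(o)\subset B_{30}(o')$. By \eqref{eq:doubling}, each $o$ admits at most $D$ such points $o'$, itself included. Greedy coloring partitions $\mathcal N$ into nonempty sets $\mathcal N_1,\dots,\mathcal N_J$, $J\leq D$, in each of which distinct points are more than $13$ apart. Put $d_j=d(\cdot,\mathcal N_j)$, so that $\min_jd_j<1$ everywhere. All contact sets below have range $\delta$.

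\textbf{Local pieces.} We claim that $\Gamma$ verifies $\BM(e^{-\delta^2/8})$ if its source lies in $\{d_j\leq6\}$ for some $j$. The hypothesis passes to restrictions, so let $\Gamma$ itself carry $(p,q)$ through a plan $\pi$.

Split $\Gamma$ into finitely many restrictions $\Gamma_o$, according to the point $o\in\mathcal N_j$ with $d(x,o)\leq6$. Their midpoint sets are disjoint. If $a_o=\pi(\Gamma_o)>0$, the normalized restriction of $\pi$ to $\Gamma_o$ has marginals supported in $B_7(o)$ and bounded by $\m/(a_op)$ and $\m/(a_oq)$. Apply Convention \ref{conv} to these marginals. The resulting midpoint measure is concentrated on $Z(\Gamma_o)$ by (C2). Thus \eqref{eq:holder} gives
\[
\m(Z(\Gamma_o))\geq\big(2\tau^{(1/2)}_{-1,N}(\delta)\big)^Na_o\,\M(p,q).
\]
The coefficient equals $\cosh\big(\delta/(2\sqrt{N-1})\big)^{1-N}\geq e^{-\delta^2/8}$. Summing over $o$ proves the claim.

\textbf{Induction over the colors.} Put $c_j=e^{-\delta^2/8}(1-C_0\delta^2)^{J-j}$. We show by downward induction on $j$ that $\Gamma$ verifies $\BM(c_j)$ whenever $d_1,\dots,d_j\geq2$ on its source. For $j=J$ the source is empty.

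Assume the assertion for some $j\geq1$. Let $\Gamma$ carry $(p,q)$, with $d_1,\dots,d_{j-1}\geq2$ on its source; again this hypothesis passes to restrictions. Apply Proposition \ref{prop:wall} with $f=d_j-4$. Then $\Gamma^-$ verifies $\BM(c_j)$ by the first step, and $\Gamma^+$ does by induction. By \eqref{eq:improve},
\[
\m(Z(\Gamma))\geq\m(Z(\Gamma^-))+\m(Z(\Gamma^+))\geq c_j(1-C_0\delta^2)\M(p,q)=c_{j-1}\M(p,q).
\]
The case $j=0$ proves the proposition with $C_1=1/8+2C_0D$.
\end{proof}

\subsection{Long transports}
\begin{proposition}\label{prop:long}
Let $\kappa=18C_1$. Every contact set of range $L$ verifies $\BM(c)$ with $c=\cosh\big(\frac L2\sqrt{\kappa/N}\big)^{-N}$.
\end{proposition}

\begin{proof}
\textbf{Singular endpoints.} Let $\mu,\mu'$ be compactly supported probabilities, not necessarily absolutely continuous. Suppose that all optimal plans between them are concentrated on $\{d<\delta\}$, where $\delta\leq\delta_0$. We claim that they have a Wasserstein midpoint $\mu''$ with
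\begin{equation}\label{eq:singular}
\E_N(\mu'')\geq\tfrac12e^{-C_1\delta^2/N}\big(\E_N(\mu)+\E_N(\mu')\big).
\end{equation}

Replace the singular parts by weakly convergent absolutely continuous approximations of the same mass, inside a fixed compact set. This gives $\mu_k\to\mu$ and $\mu'_k\to\mu'$, and does not decrease $\E_N$. Let $\pi_k$ be optimal between $\mu_k$ and $\mu'_k$. Every limit point of $(\pi_k)$ is optimal between $\mu$ and $\mu'$, so $\pi_k(\{d\geq\delta\})\to0$.

Conditioning $\pi_k$ on $\{d<\delta\}$ changes its marginals by $o(1)$ in total variation. By H\"older's inequality it changes their entropies $\E_N$ by $o(1)$. Apply (C1), Proposition \ref{prop:short} and Lemma \ref{lem:entropy} to the conditioned plans, and let $a\to\infty$. Compactness and upper semicontinuity then give \eqref{eq:singular}.

\textbf{Maximization along the geodesic.} Let $\Gamma$ have range $L$ and carry $(p,q)$ through a plan with marginals $\mu_0,\mu_1$. Take $n$ even with $\delta\coloneqq3L/n\leq\delta_0$. Choose $\nu$ in the compact set $\optgeo(\mu_0,\mu_1)$ maximizing $\sum_{j=0}^ne_j$, where $e_j\coloneqq\E_N(\mu_{j/n})$.

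Any optimal dynamical plan between $\mu_{(j-1)/n}$ and $\mu_{(j+1)/n}$ can be glued to the two remaining portions of $\nu$. The result lies in $\optgeo(\mu_0,\mu_1)$, so its geodesics have length at most $L$ by (C2). Hence every optimal plan between these two measures satisfies $d\leq2L/n<\delta$ a.e. By \eqref{eq:singular} and maximality,
\[
e_j\geq\frac{e_{j-1}+e_{j+1}}{2\cosh\omega_n}\quad(0<j<n),\qquad\text{where }\cosh\omega_n=e^{9C_1L^2/(Nn^2)},\ \omega_n>0.
\]
Subtract from $(e_j)$ the solution of the corresponding equality with the same boundary values. The difference cannot have a negative minimum, so
\[
e_{n/2}\geq\frac{e_0+e_n}{2\cosh(n\omega_n/2)}.
\]
Here $e_0\geq p^{1/N}$ and $e_n\geq q^{1/N}$, while $e_{n/2}\leq\m(Z(\Gamma))^{1/N}$ by (C2) and \eqref{eq:holder}. Since $n\omega_n\to L\sqrt{\kappa/N}$, the assertion follows.
\end{proof}

\subsection{Proof of the main theorem}
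\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Bounded displacement.} Suppose that $\mu_0,\mu_1\in\mathcal P_2(X,\m)$ admit an optimal plan with $d\leq L$ a.e. By Lemma \ref{lem:length}, all optimal plans between them have this property.

Assume first that the supports are compact. Concavity of $y\mapsto\log\cosh\sqrt y$ gives $(\cosh x)^s\leq\cosh(\sqrt s\,x)$ for $s\in(0,1]$. Use this with $s=N/N'$. Then (C1), Proposition \ref{prop:long} and Lemma \ref{lem:entropy} provide $\nu$ such that
\begin{equation}\label{eq:half}
\E_{N',a}(\mu_{1/2})\geq\sigma^{(1/2)}_{-\kappa,N'}(L)\big(\E_{N',a}(\mu_0)+\E_{N',a}(\mu_1)\big)\qquad\text{for all }N'\geq N,\ a>0.
\end{equation}
For general supports, condition the optimal plan on an exhausting sequence of compact sets. The marginals converge in total variation. The resulting dynamical plans are tight, because $X$ is proper and the lengths are at most $L$. A limit point is optimal and satisfies \eqref{eq:half} by upper semicontinuity.

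As $N'\to\infty$, $\E_{N',1}(\mu)$ tends to the mass of the absolutely continuous part of $\mu$. So \eqref{eq:half} forces $\mu_{1/2}\ll\m$. Both halves of $\nu$ have displacement at most $L/2$, and we can bisect repeatedly. The functions $t\mapsto\sigma^{(t)}_{-\kappa,N'}(L)$ and $t\mapsto\sigma^{(1-t)}_{-\kappa,N'}(L)$ satisfy the resulting midpoint recursions with equality. We obtain a Wasserstein geodesic with
\[
\E_{N',a}(\mu_t)\geq\sigma^{(1-t)}_{-\kappa,N'}(L)\E_{N',a}(\mu_0)+\sigma^{(t)}_{-\kappa,N'}(L)\E_{N',a}(\mu_1)
\]
for dyadic $t$, and then for all $t$ by upper semicontinuity. As before, $\mu_t\ll\m$. Lift the geodesic to an optimal dynamical plan and let $a\to\infty$:
\begin{equation}\label{eq:bounded}
\E_{N'}(\mu_t)\geq\sigma^{(1-t)}_{-\kappa,N'}(L)\E_{N'}(\mu_0)+\sigma^{(t)}_{-\kappa,N'}(L)\E_{N'}(\mu_1).
\end{equation}
By homogeneity, this also applies to finite measures of equal mass.

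\textbf{Decomposition by length.} Let $\mu_0,\mu_1\in\mathcal P_2(X,\m)$ be arbitrary. Split an optimal plan into its restrictions to $\{2^{j-1}<d\leq2^j\}$, $j\in\mathbb Z$, and to the diagonal. Join the marginals of the $j$-th piece by a dynamical plan $\nu^j$ satisfying \eqref{eq:bounded} with $L=2^j$. On the diagonal use constant geodesics, for which \eqref{eq:bounded} holds with $L=0$.

The sum $\nu$ of these plans has the same cost as the original plan, so it is optimal. By Lemma \ref{lem:length}(2), the lengths under $\nu^j$ still lie in $(2^{j-1},2^j]$. By Lemma \ref{lem:length}(1), the time-$t$ marginals of the pieces are mutually singular for $0<t<1$, so their entropies add. The endpoint densities of each piece are at most $\rho_0$ and $\rho_1$. Moreover $\sigma^{(t)}_{-\kappa,N'}(2^j)\geq\sigma^{(t)}_{-4\kappa,N'}(\ell)$ for $\ell>2^{j-1}$. Summation therefore gives \eqref{eq:cd} with $\sigma_{-4\kappa,N'}$ in place of $\tau_{K,N'}$.

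\textbf{Comparison of coefficients.} Put $K'=-4\kappa N/(N-1)$. For $t\in(0,1)$ let $H(x)=\log\frac{\sinh(tx)}{t\sinh x}$. Then $H(0)=H'(0)=0$, and
\[
H''(x)=\sinh^{-2}x-t^2\sinh^{-2}(tx)\leq0.
\]
Set $x=\ell\sqrt{4\kappa/N'}$ and $b=N'/(N'-1)$. Since $N'\geq N$, we have $\ell\sqrt{-K'/(N'-1)}\geq bx$. Hence
\[
\log\big(\tau^{(t)}_{K',N'}(\ell)/t\big)\leq H(bx)/b\leq H(x)=\log\big(\sigma^{(t)}_{-4\kappa,N'}(\ell)/t\big).
\]
Thus $X$ verifies $\cd(K',N)$, where $K'$ depends only on $N$. Undoing the normalization of Convention \ref{conv} proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:compact}]
By the Lebesgue number lemma, $X$ verifies $\cd(K,N)$ at some scale $r$. Given a covering, decrease $r$ until all balls of radius $10r$ in $X$ are evenly covered. The projection is then a measure-preserving isometry between corresponding balls of radius $3r$. Geodesics with endpoints in a ball of radius $r$ stay in the concentric ball of radius $3r$. So the covering space, which is complete and locally compact, verifies $\cd(K,N)$ at scale $r$ as well. Theorem \ref{thm:main} applies to both spaces.
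\end{proof}

\section{From Finsler Manifolds to Arbitrary Length Spaces}\label{sec:finsler}

\subsection{Weighted Ricci curvature of a spray}
Let $(Y,g)$ be a Riemannian manifold of dimension $m<N$, with measure $e^{-\Psi}\vol_g$. A \emph{spray} is an equation $\nabla_tv=\mathbf b(v)$ for the velocity $v$ of a curve, where $\mathbf b$ is positively $2$-homogeneous and smooth for $v\neq0$. Write $\mathbf b_v$ for its derivative in $v$. Write $\operatorname{div}\mathbf b$ for its divergence in the base point, with $v$ transported in parallel. Define
\begin{equation}\label{eq:ricci}
\begin{split}
\Ric_N^{\mathbf b}(v)\coloneqq{}&\Ric_g(v,v)+\Hess\Psi(v,v)-\operatorname{div}\mathbf b\\
&+\mathrm d\Psi(\mathbf b)-\frac14\operatorname{tr}(\mathbf b_v^2)-\frac{\big(\mathrm d\Psi(v)-\frac12\operatorname{tr}\mathbf b_v\big)^2}{N-m}.
\end{split}
\end{equation}
If $\mathbf b$ is the geodesic spray of a Finsler metric, this is its weighted Ricci curvature for the given measure.

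To see this, write the spray in coordinates as $\ddot x=-2G(x,\dot x)$, and the measure as $e^{-\psi}\mathrm dx$. Put $\mathsf D=v^j\partial_{x^j}-2G^j\partial_{v^j}$. The standard formulas \cite{Sh,Oh} are
\[
\Ric=2\partial_{x^i}G^i-\mathsf D(\partial_{v^i}G^i)-\partial_{v^j}G^i\,\partial_{v^i}G^j,\qquad\mathbf S=\partial_{v^i}G^i+\mathsf D\psi,
\]
and $\Ric_N=\Ric+\mathsf D\mathbf S-\mathbf S^2/(N-m)$. Substitute $2G^i=\Gamma^i_{jk}v^jv^k-\mathbf b^i$ and $\psi=\Psi-\log\sqrt{\det g}$. Evaluation at the center of normal coordinates gives \eqref{eq:ricci}.

\subsection{Products with a small sphere}
Let $\mathbb S$ be the round unit $2$-sphere.

\begin{proposition}\label{prop:product}
Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$, with a smooth positive measure $\m_M$. Let $K\in\R$ and $N>n+2$. For all sufficiently small $\epsilon>0$, the space
\[
X_\epsilon=\big(M\times\mathbb S,\ \max\{d_M,\epsilon d_{\mathbb S}\},\ \m_M\otimes\tfrac1{4\pi}\vol_{\mathbb S}\big)
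\]
is locally modeled on the class of measured Gromov--Hausdorff limits of $\mathfrak F(K,N)$.
\end{proposition}

\begin{proof}
Fix $(x_0,y_0)\in M\times\mathbb S$. The choices below are uniform in this point.

\textbf{A spray of positive curvature.} Let $(\Sigma,g)$ be an $n$-sphere containing a closed Euclidean unit ball $U$, with positive Ricci curvature outside $U$. For instance, take a rotationally symmetric metric whose warping function $f$ satisfies $f(s)=s$ for $s\leq1$ and $f''(s)<0$ afterwards, and which is round near the other pole.

Choose $\varphi\in C^\infty(\Sigma)$ with $\Hess\varphi=4g$ on $U$. Then $\Hess\varphi\geq3g$ on a neighborhood of $U$, and $\Ric_g$ is uniformly positive off that neighborhood. Hence
\begin{equation}\label{eq:base}
\Ric_g+t\Hess\varphi\geq3tg\qquad\text{for all sufficiently small }t\geq0.
\end{equation}
On $\mathbb S$ let $V=-\cos d_{\mathbb S}(\cdot,y_0)$, so that $\Delta V=-2V$. Let $\beta\colon\mathbb S\to[0,1]$ be smooth, vanishing near $y_0$, and equal to $1$ where $d_{\mathbb S}(\cdot,y_0)\geq\pi/3$. Then
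\begin{equation}\label{eq:fiber}
3\beta+\Delta V\geq1\quad\text{on }\mathbb S.
\end{equation}

Take a smooth function $\chi$ equal to $1$ on $[0,1/4]$ and to $0$ on $[1/3,\infty)$. For small $\zeta>0$ consider the Lagrangian
\[
\mathcal L(y,w)=\tfrac12|w|^2-\zeta V(y)\chi(|w|)
\]
on $T\mathbb S$. It is even in $w$, with positive definite Hessian in $w$. Its Euler--Lagrange equation has the form $\nabla_t\dot y=b(y,\dot y)$ with $\|b\|_{C^1}=O(\zeta)$. Here $b=-\zeta\nabla V$ for $|w|\leq1/4$, and $b=0$ for $|w|\geq1/3$.

On the Riemannian product $\Sigma\times\mathbb S$, write $v=(u,w)$ and define
\[
\Psi(x,y)=\zeta\beta(y)\varphi(x),\qquad\mathbf b(u,w)=\big(0,|u|^2b(y,w/|u|)\big),
\]
with $\mathbf b=0$ when $u=0$. We have
\begin{align*}
-\operatorname{div}\mathbf b&=\zeta\,\Delta V\,|u|^2+O(\zeta|w|^2),\\
\Hess\Psi(v,v)&=\zeta\beta\Hess\varphi(u,u)+O(\zeta|u||w|+\zeta|w|^2).
\end{align*}
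The first identity has no error term when $|w|\leq|u|/4$, and otherwise it follows from $|u|\leq4|w|$. The second line of \eqref{eq:ricci} is $O(\zeta^2|v|^2)$. The Ricci curvature of the product is $\Ric_g(u,u)+|w|^2$. By \eqref{eq:base} and \eqref{eq:fiber},
\[
\Ric_N^{\mathbf b}(v)\geq\zeta|u|^2+|w|^2-C\big(\zeta|u||w|+\zeta|w|^2+\zeta^2|u|^2\big)\geq\frac\zeta2|v|^2
\]
once $\zeta$ is small. We fix such a $\zeta$.

\textbf{Inserting a piece of $M$.} Write $\m_M=e^{-\omega}\vol_M$, and use normal coordinates at $x_0$ for the metric $\epsilon^{-2}g_M$. As $\epsilon\to0$, this metric tends to the Euclidean one and $\omega-\omega(x_0)$ tends to zero. Both converge in $C^2$ on the unit ball, uniformly in $x_0$.

Using a cutoff in $U$, change $g$ so that it equals $\epsilon^{-2}g_M$ on the ball of radius $1/2$. Likewise add to $\Psi$ a function of $x$ that equals $\omega-\omega(x_0)$ there. We keep the notation $g,\Psi,\mathbf b$, where $|u|$ now refers to the new metric. Since the changes are small in $C^2$, for small $\epsilon$ we still have
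\begin{equation}\label{eq:positive}
\Ric_N^{\mathbf b}(v)\geq\frac\zeta3|v|^2.
\end{equation}

\textbf{Realization by Finsler metrics.} For small $\eta>0$, choose a smooth strongly convex norm $\mathsf n_\eta$ on $\R^2$, even in each variable, such that
\[
\mathsf n_\eta(1,s)=1+\eta s^2/2\quad(|s|\leq1/2),\qquad\mathsf n_\eta\to\|\cdot\|_\infty\quad(\eta\to0).
\]
The first condition prescribes two opposite elliptic arcs of the unit circle, which tend in $C^1$ to segments of the sides of the unit square. One completes them to a symmetric, positively curved closed curve near the square. Put
\[
F_\eta(u,w)=\mathsf n_\eta(|u|,|w|)-\eta\zeta|u|V(y)\chi(|w|/|u|),
\]
where the last term is zero for $u=0$.

On $\{|w|>|u|/3\}$ we have $F_\eta=\mathsf n_\eta(|u|,|w|)$. This is smooth and strongly convex, and product geodesics solve its Euler--Lagrange equations. On $\{|w|<|u|/2\}$ we have
\[
F_\eta=\mathsf f(y,|u|,w),\qquad\mathsf f(y,a,w)=a\big(1+\eta\mathcal L(y,w/a)\big).
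\]
The Hessian of $\mathsf f$ in $(a,w)$ is non-negative, with only the radial direction in its kernel. Moreover
\[
\partial_a\mathsf f=1-\eta\,(w\cdot\mathcal L_w-\mathcal L)(y,w/a)>0.
\]
So $F_\eta$ is strongly convex there too, and it is a smooth reversible Finsler metric.

In the second region the Euler--Lagrange equations for the length are
\[
\nabla_t\big(\partial_a\mathsf f\cdot u/|u|\big)=0,\qquad\nabla_t(\partial_w\mathsf f)=\nabla_y\mathsf f.
\]
Along a trajectory of $\mathbf b$ with $|u|=1$, the second is the Euler--Lagrange equation of $\mathcal L$. The first holds because $u$ is parallel and the energy $w\cdot\mathcal L_w-\mathcal L$ is conserved. Thus the geodesics of $F_\eta$ are the trajectories of $\mathbf b$, reparametrized with constant speed. Its geodesic spray is therefore
\[
\mathbf b_\eta(v)=\mathbf b(v)-(\mathsf D\log F_\eta)(v)\,v,
\]
where $\mathsf D$ differentiates along the flow of $\mathbf b$.

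The function $\mathsf D\log F_\eta$ vanishes for $|w|>|u|/3$. For $|w|<|u|/2$ it equals $\mathsf D\log(1+\eta\mathcal L(y,w/|u|))$. Hence $\mathbf b_\eta\to\mathbf b$ smoothly on the unit sphere bundle, although the metrics $F_\eta$ degenerate. By \eqref{eq:ricci} and \eqref{eq:positive}, the closed Finsler manifold $(\Sigma\times\mathbb S,F_\eta,e^{-\Psi}\vol)$ satisfies $\Ric_N\geq\zeta/4$ for all small $\eta$.

\textbf{Passing to the limit.} The metric $\epsilon F_\eta$ satisfies $\Ric_N\geq\zeta/(4\epsilon^2)$, which exceeds $K$ for small $\epsilon$. As $\eta\to0$, the ratio $F_\eta/\max\{|u|,|w|\}$ tends uniformly to $1$. Hence
\[
\big(\Sigma\times\mathbb S,\ \epsilon\max\{d_g,d_{\mathbb S}\},\ c\,e^{-\Psi}\vol\big)
\]
is a limit of $\mathfrak F(K,N)$ for every constant $c>0$. Recall that $\beta$ vanishes near $y_0$. For a suitable $c$, this space therefore contains an open set isomorphic to a neighborhood of $(x_0,y_0)$ in $X_\epsilon$.
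\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nogo}]
Let $M$ be a closed connected Riemannian surface with a smooth positive measure. By (F), (S) and Proposition \ref{prop:product}, the spaces $X_\epsilon$ are locally modeled on $\mathcal C$ for small $\epsilon$. They belong to $\mathcal C$ by (L). Since $X_\epsilon\to M$ as $\epsilon\to0$, we get $M\in\mathcal C$ from (S).

By a theorem of Cassorla \cite{Ca}, every compact length space is a Gromov--Hausdorff limit of closed connected Riemannian surfaces. Given a finite measure on the limit, transfer it to these surfaces by Borel approximate isometries and approximate the results weakly by smooth positive measures. This gives measured Gromov--Hausdorff convergence, and (S) completes the proof.
\end{proof}

\begin{remark}
By \cite{Oh} and the stability of the curvature-dimension condition \cite{St}, the spaces $X_\epsilon$ verify $\cd_{\loc}(K,N)$ for small $\epsilon$. So for every $K\in\R$ and $N>4$, closed $4$-manifolds verifying $\cd_{\loc}(K,N)$ are dense among all compact length metric-measure spaces. This is consistent with Theorem \ref{thm:main}, since the scale at which the condition holds need not stay bounded below.
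\end{remark}

\end{document}
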